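\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Kx}{\mathbb{K}(\!(x)\!)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Frac}{\operatorname{Frac}}

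\begin{document}
\baselineskip=14pt

\title{Forms in many variables over the field of power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{power series rings, quasi-algebraic closure, $C_i$ fields, diagonal forms, systems of quadratic forms, valuations}

\begin{abstract}
We study how far the field $\Kx$ of power series in $n$ indeterminates over an algebraically closed field is from being algebraically closed. We prove that $r$ forms of degree at most $d$ over $\Kx$ have a nontrivial common zero as soon as the number of variables exceeds a bound depending only on $n$, $d$ and $r$. For diagonal forms of degree invertible in $\K$ the bound is polynomial in $d$. For systems of quadratic forms in characteristic zero we obtain the optimal bound $2^nr$. This settles the quadratic case of Lang's question whether $\Kx$ is a $C_n$ field.
\end{abstract}

\maketitle

\section{Introduction}

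Let $\K$ be an algebraically closed field, let $x=(x_1,\ldots,x_n)$ with $n\geq1$, and write $\Kx$ for the fraction field of $\K[[x]]$. This paper is about polynomial equations over $\Kx$, and about which of them can be solved without leaving this field.

Consider first one equation in one unknown, in characteristic zero. Its roots can be expanded as Laurent Puiseux series supported in a translate of a strongly convex cone \cite{Mc}, \cite{AR}. Aroca, Decaup and Rond \cite{ADR} proved that the smallest such cone containing the first orthant is rational. For $n\geq2$ this cone is usually larger than the orthant, and it records the failure of the root to be a power series. One expects this failure to disappear when there are many more unknowns than equations.

Lang's theory of quasi-algebraic closure \cite{La} makes the expectation precise. A field is called $C_i$ if any $r$ forms of degree $d$ in more than $d^ir$ variables have a nontrivial common zero. Lang proved that $\K(x)$ is $C_n$ and that $\K(\!(x_1)\!)$ is $C_1$. By Greenberg's theorem \cite{Gr}, the iterated Laurent series field $\K(\!(x_1)\!)\cdots(\!(x_n)\!)$ is $C_n$ too. The question whether $\Kx$ is $C_n$ goes back to Lang's work. It asks for solutions whose support lies in the first orthant.

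For $n\geq 2$ the field $\Kx$ carries no nontrivial Henselian valuation, so neither Greenberg's argument nor the recent transfer principles of \cite{GK} apply to it. The published results concern small values of $n$. Choi, Dai, Lam and Reznick \cite{CDLR} obtained the expected bound for diagonal forms when $n=2$, by Weierstrass preparation. Quadratic forms over finite extensions of $\K(\!(x_1,x_2)\!)$, and over function fields over it, are treated in \cite{COP}, \cite{HHK} and \cite{Le}. Hu \cite{Hu} obtained the expected bound for one quadratic form when $n=3$. For arbitrary $n$, Benoist \cite{Be} bounded the length of sums of squares by a cohomological method, which is specific to Pfister forms. For $n\geq4$ we know of no published result showing that forms of a given degree $d\geq2$ have a zero once the number of variables is large enough.

Our first main result provides such a bound in every dimension, degree and characteristic.

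\begin{thm}\label{thm_all}
For all $n$, $d$, $r$ there is an integer $\Omega(n,d,r)$ with the following property. If $\K$ is algebraically closed, then any $r$ forms of degree at most $d$ over $\Kx$, in at least $\Omega(n,d,r)$ variables, have a nontrivial common zero in $\K[[x]]$.
\end{thm}

By a theorem of Brauer \cite{Br}, the essential case is that of one diagonal form. Here our bound is polynomial in the degree, and it holds for a larger class of fields.

\begin{thm}\label{thm_diag}
Let $A$ be a complete Noetherian local domain of dimension $n\geq1$ with algebraically closed residue field. Let $L$ be a field of transcendence degree $m$ over $\Frac(A)$, and let $d$ be invertible in $A$. Then every form $a_1X_1^d+\cdots+a_NX_N^d$ over $L$ with $N\geq(2d)^{3(n+m)}$ has a nontrivial zero in $L$.
\end{thm}

For arbitrary systems of quadratic forms we obtain exactly the bound predicted by Lang's question.

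\begin{thm}\label{thm_quad}
Let $\K$ be algebraically closed of characteristic zero. Any $r$ quadratic forms over $\Kx$ in more than $2^nr$ variables have a nontrivial common zero in $\K[[x]]$.
\end{thm}

The bound is optimal for all $n$ and $r$ (Example \ref{ex_sharp}). The case $r=1$ is the problem on the $u$-invariant discussed in \cite{CDLR} and \cite{Hu}. For general $r$ the theorem gives a rational point, which is stronger than a point over an extension of odd degree.

In characteristic zero these results extend to other local rings, for instance to convergent power series.

\begin{cor}\label{cor_hens}
Let $A$ be an excellent Henselian local domain of dimension $n\geq1$ whose residue field is algebraically closed of characteristic zero. Let $L$ have transcendence degree $m$ over $\Frac(A)$. Then the three theorems hold over $L$, with the bounds $\Omega(n+m,d,r)$, $(2d)^{3(n+m)}$ and $2^{n+m}r$.
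\end{cor}

They also give a normal form for the elements of the algebraic closure.

\begin{cor}\label{cor_normal}
Let $s\geq1$. Every separable extension of $\Kx$ of finite degree $\delta\geq2\,\Omega(n,s,s)$ is generated by a root of a polynomial
$$T^\delta+c_{s+1}T^{\delta-s-1}+\cdots+c_\delta,\qquad c_i\in\K[[x]].$$
\end{cor}

We do not reach the bound $d^nr$ when $d\geq3$, so Lang's question in its full generality is not answered here. Remark \ref{rem_limit} describes the obstacle.

We begin with Theorem \ref{thm_diag}. The compactness of the space of valuations plays the role that the compactness of the space of orders has in \cite{ADR}. Together with a lemma on piecewise linear functions, it lets us rescale the variables so that many terms of the form have the same size at every point of a projective model. We then show that a block of terms represents the general element of a fractional ideal. This is a tangent space computation, similar to the one used in \cite{FOS} for the Waring problem. A linear relation between these ideals yields the zero.

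The proof of Theorem \ref{thm_quad} is longer, and its model is Heath-Brown's work on $p$-adic quadratic forms \cite{HB}. He minimizes the system as in \cite{BL}, bounds the loci of forms of given rank in the pencil through their tangent spaces, and counts points. We follow these three steps over $\K[[x]]$. The main new point is a minimization in all codimensions, in the spirit of Langton \cite{Lg}, which we show to terminate by restricting to a flag of linear subspaces. It relies on Kempf's optimal filtrations \cite{Ke}, applied to a notion of semistability close to Derksen's $G$-stable rank \cite{De}. A second new point is a refinement of the tangent space bound which gains a factor $2$ and makes the result sharp.

The last two sections contain examples and the proof of Theorem \ref{thm_all} in positive characteristic.

\section{Valuations and piecewise linear functions}\label{sec_val}

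In this section and the next, $A$ and $L$ are as in Theorem \ref{thm_diag}. We write $\m$ for the maximal ideal of $A$ and $\K$ for its residue field, and we set $e:=n+m$. We may assume that $d\geq2$ and that $L$ is finitely generated over $\Frac(A)$.

A \emph{model} is an integral projective $A$-scheme $Y$ with function field $L$. Its closed fibre $Y_\K$ has dimension at most $e-1$ and meets every nonempty closed subset of $Y$.

\subsection{The space of valuations}

The valuations of $L$ that are nonnegative on $A$ form a quasi-compact space for the Zariski topology \cite[Ch. VI, Theorem 40]{ZS}. Each of them has rational rank at most $e$, by Abhyankar's inequality \cite{Ab}. The following lemma is a weak form of the finiteness theorem for tropical varieties \cite{BG}.

\begin{lem}\label{lem_trop}
Let $a=(a_1,\ldots,a_N)\in(L^*)^N$. There are finitely many rational subspaces $T_l\subset\R^N$ of dimension at most $e$ with the following property. For every valuation $v$ of $L$ that is nonnegative on $A$, there is $l$ such that $v(a^\alpha)=0$ for all $\alpha\in\Z^N\cap T_l^\perp$.
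\end{lem}

\begin{proof}
For a given $v$, the kernel of $\alpha\mapsto v(a^\alpha)$ is a saturated subgroup of $\Z^N$ of corank at most $e$. The valuations that vanish on $a^\alpha$ for all $\alpha$ in a basis of this subgroup form an open neighbourhood of $v$. Finitely many such neighbourhoods cover the space.
\end{proof}

\subsection{Making a minimum occur many times}

A function on $\R^N$ is \emph{integral piecewise linear} if, on each cone of some complete rational fan, it agrees with a linear form with integer coefficients.

\begin{lem}\label{lem_pl}
Let $T\subset\R^N$ be a finite union of rational subspaces of dimension at most $e$, and let $A_1,\ldots,A_q$ be integral piecewise linear functions. There are integral piecewise linear functions $\phi_1,\ldots,\phi_q$ such that, at every point of $T$, the minimum of the functions $\psi_i:=A_i+d\phi_i$ is attained by at least $q/d^e$ indices.
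\end{lem}

\begin{proof}
Choose a complete regular fan such that the $A_i$ are linear on its cones and $T$ is a union of cones. For a cone $\s$, write $i\sim_\s j$ if $A_i\equiv A_j \pmod d$ at each primitive generator of $\s$. Call an equivalence class \emph{large} if it has at least $q/d^{\dim\s}$ elements. We define the $\psi_i$ on $\s$ by induction on $\dim\s$, so that:
\begin{itemize}
\item[a)] $\psi_i=\psi_j$ on $\s$ whenever $i\sim_\s j$;
\item[b)] at each point of $\s$ the minimum is attained by the members of a large class of $\sim_\s$.
\end{itemize}
There is nothing to do for $\s=\{0\}$. Let $\s$ have primitive generators $\rho_1,\ldots,\rho_c$, and put $\rho=\sum\rho_l$. For $\om=\sum\om_l\rho_l\in\s$ set $\varepsilon(\om)=\min_l\om_l$ and $\pi(\om)=\om-\varepsilon(\om)\rho$, which lies in $\partial\s$. Let $c_i$ be the integer congruent to $A_i(\rho)$ modulo $d$ that lies in $[0,d[$ if the class of $i$ is large, and in $[d,2d[$ otherwise. Define
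$$\psi_i(\om)=\psi_i(\pi(\om))+c_i\,\varepsilon(\om).$$
Then $(\psi_i-A_i)/d$ is integral piecewise linear on $\s$. Property a) holds because $i\sim_\s j$ implies $c_i=c_j$ and $i\sim_\tau j$ for all faces $\tau$ of $\s$.

The point $\pi(\om)$ lies on a facet $\tau$, so the minimum at $\pi(\om)$ is attained by a large class of $\sim_\tau$. This class splits into at most $d$ classes of $\sim_\s$, and one of them is large. By the choice of the $c_i$, its members are at most equal at $\om$ to every $\psi_j$ whose class is not large. With a), this gives b). The cones contained in $T$ have dimension at most $e$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop_model}
Let $h\geq1$, and let $a_{\kappa i}\in L^*$ for $1\leq\kappa\leq d^e+1$ and $1\leq i\leq d^eh$. There are a model $Y$ and invertible subsheaves $\M_{\kappa i}$, $\PP_\kappa$ of the constant sheaf $L$ on $Y$ such that, for every $\kappa$:
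\begin{itemize}
\item[i)] $a_{\kappa i}\M_{\kappa i}^d\subset\PP_\kappa$ for all $i$, and at each point of $Y$ equality holds for at least $h$ values of $i$;
\item[ii)] $\PP_\kappa\subset\sum_{\kappa'\neq\kappa}\PP_{\kappa'}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $N$ be the number of pairs $(\kappa,i)$, let $\om_{\kappa i}$ be the coordinates on $\R^N$, and let $T$ be the union of the subspaces given by Lemma \ref{lem_trop}. For each $\kappa$, Lemma \ref{lem_pl} gives functions $\phi_{\kappa i}$ such that the minimum
$$D_\kappa:=\min_i(\om_{\kappa i}+d\phi_{\kappa i})$$
is attained at least $h$ times at every point of $T$. Now apply the lemma to the $d^e+1$ functions $D_\kappa$. After adding a function depending only on $\kappa$ to each $\phi_{\kappa i}$, we may assume that $\min_\kappa D_\kappa$ is attained at least twice at every point of $T$.

Choose a projective fan $\Sigma$ such that the $\phi_{\kappa i}$, the $D_\kappa$ and $\min_\kappa D_\kappa$ are linear on its cones, and such that each $T_l$ is a union of cones. The $a_{\kappa i}$ define an $L$-point $a$ of the torus of the toric scheme $X_\Sigma$. Given any model $Y_0$, let $Y$ be the closure of the corresponding $L$-point in $Y_0\times X_\Sigma$.

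An integral function $\phi$ that is linear on the cones defines an invertible subsheaf $\OO_\phi\subset L$ on $Y$. Over the affine chart of a cone $\s$, it is generated by $a^\alpha$, where $\alpha\in\Z^N$ agrees with $\phi$ on $\s$. If $\phi\geq\phi'$ on $\s$, then $\OO_\phi\subset\OO_{\phi'}$ over this chart. Set $\M_{\kappa i}=\OO_{\phi_{\kappa i}}$ and $\PP_\kappa=\OO_{D_\kappa}$. The inclusions in i) hold.

Let $y\in Y$, and let $v$ be a valuation centred at $y$. By Lemma \ref{lem_trop}, the map $\alpha\mapsto v(a^\alpha)$ factors through the dual lattice of some $T_l$. The cones contained in $T_l$ form a complete fan of $T_l$. By the valuative criterion of properness, one of them, say $\s$, satisfies $v(a^\alpha)\geq0$ for all $\alpha\in\s^\vee\cap\Z^N$. Hence $y$ lies over the chart of $\s$. An index that attains one of our minima at a point of the relative interior of $\s$ attains it on all of $\s$, by linearity. This gives i) and ii) at $y$.
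\end{proof}

\section{Proofs of Theorem \ref{thm_diag} and of Theorem \ref{thm_all} in characteristic zero}

We first show that one block of terms has a surjective differential at some point. Set
$$\nu:=e(d-1),\qquad N_0:=\binom{ed-1}{e-1},\qquad h:=N_0+e-1.$$
Thus $N_0$ is the number of monomials of degree $\nu$ in $e$ variables.

\begin{prop}\label{prop_onto}
Let $Y$ be a model, and let $\M_i$, $\PP$, $\HH$ be invertible subsheaves of $L$, where the $\M_i$ are finitely many and globally generated and $\HH$ is ample. Let $a_i\in L^*$ satisfy $a_i\M_i^d\subset\PP$, with equality at each point for at least $h$ values of $i$. For $t$ large, set
$$M_i=H^0(Y,\M_i\HH^{\nu t}),\qquad P=H^0(Y,\PP\HH^{d\nu t}).$$
Then there are $u_i\in M_i$ with $\sum_ia_iu_i^{d-1}M_i=P$.
\end{prop}

\begin{proof}
Let $\xi=(\xi_1,\ldots,\xi_e)$ be indeterminates. For a monomial $\xi^\gamma$ of degree $d\nu-e$ we have
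$$\sum_l\left\lfloor\frac{\gamma_l}{d-1}\right\rfloor\geq\frac{d\nu-e-e(d-2)}{d-1}=\nu.$$
So $\xi^\gamma$ is divisible by the $(d-1)$-th power of a monomial of degree $\nu$. The condition that the $(d-1)$-th powers of $N_0$ forms of degree $\nu$ generate $\K[\xi]$ in degree $d\nu-e$ is therefore nonempty, and it is open. Choose forms $G_i\in A[\xi]_\nu$ such that the reductions of any $N_0$ of them satisfy it.

Since $\dim Y_\K\leq e-1$ and $\K$ is infinite, we can choose sections $\epsilon_i\in H^0(Y,\M_i)$ such that no $e$ of them have a common zero on $Y_\K$. At each point of $Y_\K$, at least $N_0$ of the maps $a_i\epsilon_i^{d-1}:\M_i\to\PP$ are then isomorphisms. Hence the morphism
$$\bigoplus_i\M_i\otimes_A A[\xi]_{\nu-e}\longrightarrow\PP\otimes_AA[\xi]_{d\nu-e},\qquad (f_i\otimes g_i)_i\longmapsto\sum_ia_i\epsilon_i^{d-1}f_i\otimes G_i^{d-1}g_i,$$
is surjective along $Y_\K$, and so everywhere. It does not depend on $t$. By Serre's vanishing theorem, its twist by $\HH^{et}$ is surjective on global sections for $t$ large.

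Now substitute for the $\xi_l$ sections of $\HH^t$ without common zero. Their Koszul complex is exact. For $t$ large the sheaves $\PP\HH^{jt}$ with $j\geq1$ have no higher cohomology, so
$$\sum_l\xi_lH^0(Y,\PP\HH^{jt})=H^0(Y,\PP\HH^{(j+1)t})\qquad\text{for } j\geq e.$$
Thus the substitution maps $H^0(Y,\PP\HH^{et})\otimes A[\xi]_{d\nu-e}$ onto $P$. It also maps $H^0(Y,\M_i\HH^{et})\otimes A[\xi]_{\nu-e}$ into $M_i$. The elements $u_i=\epsilon_iG_i(\xi)$ have the required property.
\end{proof}

\begin{lem}\label{lem_hensel}
In the situation of Proposition \ref{prop_onto}, there is a nonempty Zariski open subset $U$ of $P/\m P$ such that every element of $P$ whose class lies in $U$ is of the form $\sum a_iw_i^d$ with $w_i\in M_i$.
\end{lem}

\begin{proof}
Let $M=\bigoplus M_i$ and $\Phi(w)=\sum a_iw_i^d$. The $A$-modules $M$ and $P$ are finitely generated, and $\Phi$ induces a polynomial map $M/\m M\to P/\m P$. Since $d$ is invertible, the differential of this map is surjective at the class of $(u_i)$. Let $U$ be the image of the locus where the differential is surjective. It is open, because smooth morphisms are open.

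Let $f\in P$ have its class in $U$. Choose $w\in M$ over this locus with $f-\Phi(w)\in\m P$. By Nakayama's Lemma, $d\Phi_w:M\to P$ is surjective. So if $f-\Phi(w)\in\m^jP$ with $j\geq 1$, there is $w'\in\m^jM$ with $f-\Phi(w+w')\in\m^{2j}P$. The process converges because $A$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_diag}]
We have $N_0\geq e$, so $h\leq2N_0\leq\binom{ed}{e}\leq(3d)^e$. Therefore $(d^e+1)d^eh\leq(2d)^{3e}$. We may assume that no coefficient is zero and, after discarding variables, that the coefficients are indexed as in Proposition \ref{prop_model}.

Take $Y$, $\M_{\kappa i}$ and $\PP_\kappa$ from that proposition, and an ample sheaf $\HH\subset L$. Multiplying every $\M_{\kappa i}$ by $\HH^{t_0}$ and every $\PP_\kappa$ by $\HH^{dt_0}$, we may assume that the $\M_{\kappa i}$ are globally generated. For $t$ large, the modules $P_\kappa=H^0(Y,\PP_\kappa\HH^{d\nu t})$ are nonzero. By ii) and Serre's vanishing theorem they satisfy
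$$P_\kappa\subset\sum_{\kappa'\neq\kappa}P_{\kappa'}.$$
So the module $\mathcal R$ of tuples $(f_\kappa)\in\bigoplus P_\kappa$ with $\sum f_\kappa=0$ maps onto each $P_\kappa$.

Let $U_\kappa\subset P_\kappa/\m P_\kappa$ be given by Lemma \ref{lem_hensel}, with the origin removed. The preimages of the $U_\kappa$ in the vector space $\mathcal R/\m\mathcal R$ are nonempty and open, so they meet. We obtain a relation $\sum f_\kappa=0$ in which each $f_\kappa$ is nonzero and of the form $\sum_ia_{\kappa i}w_{\kappa i}^d$. The $w_{\kappa i}$ form a nontrivial zero.
\end{proof}

We now recall Brauer's theorem. Explicit values of its bound are given in \cite{Wo}.

\begin{thm}[\cite{Br}]\label{thm_brauer}
Let $F$ be a field. Assume that for each $j\leq d$ every diagonal form of degree $j$ in $\varphi_j$ variables has a nontrivial zero over $F$. Then any $r$ forms of degree at most $d$ have a nontrivial common zero over $F$, provided the number of variables exceeds a bound depending only on $d$, $r$ and $\varphi_1,\ldots,\varphi_d$.
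\end{thm}

In characteristic zero, Theorem \ref{thm_all} follows from Theorems \ref{thm_diag} and \ref{thm_brauer}, after clearing denominators in the solution.

\section{Proof of Theorem \ref{thm_quad}}

In this section $\K$ has characteristic zero, $R=\K[[x]]$, and $\m$ is the maximal ideal of $R$. We may assume that the forms have coefficients in $R$.

We may also assume that $\K$ is uncountable. Indeed, suppose there is a zero over $\K'[[x]]$, for some extension $\K'$ of $\K$, that is nonzero modulo $(x)^c$. By the Nullstellensatz there is then, for every $m\geq c$, a solution modulo $\m^m$ over $R$ that is nonzero modulo $\m^c$. The strong approximation theorem \cite{PP} states that, for $m$ large, every solution modulo $\m^m$ is congruent modulo $\m^c$ to an exact solution.

\subsection{Preliminary results}

\begin{lem}\label{lem_compact}
Let $M$ be a finitely generated $R$-module. Let $\Sigma_1\supset\Sigma_2\supset\cdots$ be nonempty subsets of $M$, each of which is the preimage of a constructible subset of some $M/\m^mM$. Then $\bigcap\Sigma_i\neq\emptyset$.
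\end{lem}

\begin{proof}
Identify $M$ with a product of at most countably many copies of $\K$, compatibly with the $\m$-adic filtration. The projections of the $\Sigma_i$ to the first factor are nonempty and decreasing, and each is finite or cofinite. They have a common point because $\K$ is uncountable. Fix this coordinate and continue with the next one.
\end{proof}

\begin{defi}
A \emph{system} over a ring $B$ is a triple $\B=(M,P,b)$, where $M$ and $P$ are finitely generated $B$-modules and $b:M\times M\to P$ is a symmetric bilinear map whose values generate $P$. For a submodule $E\subset M$, we write $E^2$ for the submodule generated by $b(E,E)$. The triple $(E,E^2,b)$ is a \emph{subsystem} of $\B$.
\end{defi}

If an ideal $I$ annihilates $M/E$, then $I^2$ annihilates $P/E^2$. We write $\codim$ for the dimension of a quotient over the base field.

\begin{defi}
Let $(V,W,b)$ be a system over a field $F$. A \emph{filtration} of it consists of increasing families of subspaces $V_\alpha$ and $W_\alpha$, $\alpha\in\R_{\geq0}$, with $b(V_\alpha,V_\beta)\subset W_{\alpha+\beta}$, of the following form. There are bases $(e_i)$ of $V$ and $(f_a)$ of $W$, and weights $v_i,w_a\geq0$, such that $V_\alpha$ is spanned by the $e_i$ with $v_i\leq\alpha$ and $W_\alpha$ by the $f_a$ with $w_a\leq\alpha$. We set
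$$|V_\bullet|=\sum v_i=\int_0^\infty\codim V_\alpha\,d\alpha,\qquad |W_\bullet|=\sum w_a=\int_0^\infty\codim W_\alpha\,d\alpha.$$
For $s>0$, the system is \emph{$s$-semistable} if $|V_\bullet|\geq s|W_\bullet|$ for every filtration over an algebraic closure $\overline F$.
\end{defi}

In coordinates, the condition on $b$ says that $b_{ij}^a=0$ whenever $w_a>v_i+v_j$. By the Nullstellensatz, semistability is unaffected by extension of the field. The next lemma is Kempf's argument \cite{Ke} in this setting.

\begin{lem}\label{lem_kempf}
Let $F$ have characteristic zero, and let $B$ be a finite-dimensional commutative $F$-algebra. Let $\B=(V,W,b)$ be a system over $B$, viewed also as a system over $F$.
\begin{itemize}
\item[i)] If $\B$ is not $s$-semistable, it has a filtration by $B$-submodules with $|V_\bullet|<s|W_\bullet|$. It also has a $B$-submodule $E\subset V$ with $\codim E<2s\codim E^2$.
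\item[ii)] If $\B$ is $s$-semistable, so is its base change to any quotient of $B$. If the base changes to all local factors of $B$ are $s$-semistable, so is $\B$.
\end{itemize}
\end{lem}

\begin{proof}
On filtrations over $\overline F$ consider the function
$$\Psi=s\sum w_a-\sum v_i-\sum v_i^2-\sum w_a^2.$$
For fixed bases the admissible weights form a closed convex cone, and only finitely many cones occur. So $\Psi$ attains its maximum. If $\B$ is not $s$-semistable, scaling the weights shows that the maximum is positive.

Any two filtrations of a vector space have a common adapted basis. Hence any two filtrations of $\B$ lie in the cone attached to one pair of bases. As $\Psi$ is strictly concave on this cone, the maximizer is unique. It is therefore invariant under the Galois group of $\overline F/F$, and under the automorphisms $(\beta,\beta^2)$ for $\beta$ a unit of $B\otimes\overline F$. Every such unit is a square, and the units span $B\otimes \overline F$. So the maximizer is defined over $F$ and consists of $B$-submodules. It satisfies
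$$\int_0^\infty\codim V_\alpha\,d\alpha<s|W_\bullet|=2s\int_0^\infty\codim W_{2\alpha}\,d\alpha.$$
Since $V_\alpha^2\subset W_{2\alpha}$, we can take $E=V_\alpha$ for some $\alpha$.

For ii), the preimage of a filtration of a quotient has the same total weights, and a filtration by submodules splits along the local factors.
\end{proof}

\begin{lem}\label{lem_family}
Let $\B=(M,P,b)$ be a system over a Noetherian ring $B$. Let $Z$ be the set of primes at which the fibre of $\B$ is not $s$-semistable.
\begin{itemize}
\item[i)] The set $Z$ is closed.
\item[ii)] Suppose that $Z\subset V(t)$ for some $t\in B$. Then there is a constant $C$ such that, for every homomorphism $B\to\K[[T]]$ sending $t$ to $T$ and every submodule $E\subset M\otimes_B\K[[T]]$ of finite codimension,
$$s\codim E^2\leq\codim E+C.$$
\end{itemize}
\end{lem}

\begin{proof}
Choose surjections $B^\mu\to M$ and $B^\rho\to P$, generators $z_l$ of the kernel of the second one, and a bilinear lift $\tilde b$ of $b$. Given bases of the two free modules over a $B$-algebra, and weights $v_i,w_a\geq0$, call \emph{forbidden} the coordinates $\tilde b_{ij}^a$ with $w_a>v_i+v_j$ and the coordinates $z_l^a$ with $w_a>0$.

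Taking preimages and images of filtrations gives the following criterion. A geometric fibre fails to be $s$-semistable if and only if there are bases, and weights with $\sum v_i<s\sum w_a$, for which all forbidden coordinates vanish. Only finitely many sets of forbidden coordinates arise from such weights. For fixed weights, their vanishing is a closed condition on the two flags defined by the bases. Flag schemes are proper, and this proves i).

Under the assumption of ii), there is an integer $l_0$ such that each of these finitely many sets generates an ideal containing $t^{l_0}$ in the coordinate ring of $\mathrm{GL}_\mu\times\mathrm{GL}_\rho$ over $B$. Given $E$, choose bases over $\K[[T]]$ in which the preimages of $E$ and $E^2$ are $\bigoplus T^{v_i}\K[[T]]e_i$ and $\bigoplus T^{w_a}\K[[T]]f_a$. Then $\tilde b^a_{ij}$ has order at least $w_a-v_i-v_j$, and $z_l^a$ has order at least $w_a$. So all coordinates that are forbidden for the weights $v_i$ and $\max(w_a-l_0,0)$ have order greater than $l_0$. They do not generate an ideal containing $T^{l_0}$. Hence
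$$\codim E=\sum v_i\geq s\sum\max(w_a-l_0,0)\geq s(\codim E^2-\rho l_0).\qedhere$$
\end{proof}

We will cut submodules into slices along an element $t$ of the ring. For $E\subset M$ and $j\geq 0$, let $E^{(j)}$ be the image of $(E:t^j)$ in $M/tM$. The slices increase with $j$, and the quotient of $M/tM$ by $E^{(j)}$ is $t^j(M/E)/t^{j+1}(M/E)$. If $M/E$ is finite-dimensional and $t$ acts nilpotently on it, then
\begin{equation}\label{eq_slices}
\codim(E:t^{j_0})=\sum_{j\geq j_0}\codim E^{(j)}\qquad\text{for all } j_0\geq0.
\end{equation}
Moreover, $b(E,E')\subset Q$ implies $b(E^{(j)},E'^{(j)})\subset Q^{(2j)}$.

\begin{rem}\label{rem_CH}
Let $X$ be a finitely generated module over $\K[[x_1,\ldots,x_{c-1},t]]$ with $\dim X/tX\leq w$. Then $X$ is generated by at most $w$ elements over $\K[[t]]$. By the Cayley--Hamilton Theorem, it is annihilated by Weierstrass polynomials $g_i\in\K[[t]][x_i]$ of degree $w$, for $1\leq i<c$.
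\end{rem}

\subsection{Minimization in all codimensions}

Let $N>2^nr$ be the number of variables. Fix rational numbers $\s_c$ with
$$N/r>\s_0>2\s_1>4\s_2>\cdots>2^{n-1}\s_{n-1}>2^n.$$
For $0\leq c\leq n-1$ set
$$R_c=R/(x_{c+1},\ldots,x_n),\qquad\Lambda_c=V(x_{c+1},\ldots,x_n),\qquad S_c=\K[[x_{c+1},\ldots,x_n]].$$
A finitely generated $R$-module is finite over $S_c$ if and only if its support meets $\Lambda_c$ in at most the point $\m$. For a prime $\p$ of $R$ with residue field $\kappa(\p)$, consider the Taylor expansion in the first $c$ variables:
$$\tau_{c,\p}:R\longrightarrow\kappa(\p)[[y_1,\ldots,y_c]],\qquad f\longmapsto\sum_{\alpha\in\N^c}\frac{\partial^\alpha f}{\alpha!}(\p)\,y^\alpha.$$

\begin{defi}
Let $\B=(M,P,b)$ be a system over $R$. A prime $\p$ is \emph{$c$-good} if, for every $m$, the base change of $\B$ to $\kappa(\p)[y]/(y)^m$ along $\tau_{c,\p}$ is $\frac{\s_c}2$-semistable over $\kappa(\p)$. Let $Z_c$ be the set of primes that are not $c$-good. We say that $\B$ satisfies $(H_c)$ if
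$$Z_i\cap\Lambda_{i+1}\subset\{\m\}\qquad\text{for all } i<c.$$
\end{defi}

Whether $\p$ is $c$-good depends only on the localization of $\B$ at $\p$. The condition $(H_0)$ is empty.

\begin{lem}\label{lem_Z}
The set $Z_c$ is a countable union of closed sets, and $Z_c\subset Z_{c-1}$ for $c\geq1$.
\end{lem}

\begin{proof}
The first assertion follows from Lemma \ref{lem_family} i), applied to the base changes of $\B$ along the Taylor maps $R\to R[y]/(y)^m$.

Let $\p$ be $(c-1)$-good, and let $(V_\bullet,W_\bullet)$ be a filtration by submodules of the base change of $\B$ to $\kappa(\p)[y_1,\ldots,y_c]/(y)^m$. Slice it along $y_c$. For each $j$, the pair $(V_\bullet^{(j)},W_\bullet^{(2j)})$ is a filtration of the base change to $\kappa(\p)[y_1,\ldots,y_{c-1}]/(y)^m$. Using \eqref{eq_slices} and $|W_\bullet^{(2j+1)}|\leq|W_\bullet^{(2j)}|$, we get
$$|V_\bullet|=\sum_j|V^{(j)}_\bullet|\geq\frac{\s_{c-1}}2\sum_j|W^{(2j)}_\bullet|\geq\frac{\s_{c-1}}4|W_\bullet|\geq\frac{\s_c}2|W_\bullet|.$$
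By Lemma \ref{lem_kempf} i), $\p$ is $c$-good.
\end{proof}

\begin{prop}\label{prop_bound}
Suppose that $\B$ satisfies $(H_c)$. There is a constant $C_c$ such that every submodule $E\subset M\otimes R_c$ of finite codimension satisfies
$$\s_c\codim E^2\leq\codim E+C_c.$$
\end{prop}

\begin{proof}
We use induction on $c$. For $c=0$ the modules are finite-dimensional. Let $c\geq1$, put $t=x_c$, and replace $M$ and $P$ by their base changes to $R_c$. Choose $w\geq1$ such that $2\s_c(\ell+C_{c-1})\leq\s_{c-1}\ell$ for all $\ell>w$. Let $\ell_j=\codim E^{(j)}$, and let $j_0$ be the first index with $\ell_{j_0}\leq w$.

\emph{The large slices.} The slices of $E^2$ of indices $2j$ and $2j+1$ contain $(E^{(j)})^2$. The induction hypothesis and the choice of $w$ give
\begin{equation}\label{eq_head}
\s_c\sum_{j<2j_0}\codim(E^2)^{(j)}\leq\sum_{j<j_0}\ell_j.
\end{equation}

\emph{The small slices.} Put $E'=(E:t^{j_0})$, so that $E'^2\subset(E^2:t^{2j_0})$. By \eqref{eq_slices} and \eqref{eq_head}, it suffices to prove
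\begin{equation}\label{eq_tail}
\s_c\codim E'^2\leq\codim E'+C
\end{equation}
with $C$ independent of $E$. We apply Remark \ref{rem_CH} to $M/E'$ and square the resulting polynomials. This shows that $M/E'$ and $P/E'^2$ are annihilated by Weierstrass polynomials of degree $2w$ in each of $x_1,\ldots,x_{c-1}$. These are specializations of the universal polynomials $g_i=x_i^{2w}+\sum_{l<2w}z_{il}x_i^l$. Set
$$B=\K[[t,z]],\qquad D=B[[x_1,\ldots,x_{c-1}]]/(g_1,\ldots,g_{c-1}).$$
The ring $D$ is finite over $B$, so $\B\otimes_RD$ is a system over $B$. By Lemma \ref{lem_family} ii), inequality \eqref{eq_tail} follows once we know that its fibres outside $V(t)$ are $\frac{\s_{c-1}}2$-semistable.

Let $B\to F$ be a homomorphism to an algebraically closed field that does not kill $t$, and let $D'$ be a local factor of $D\otimes_BF$. Let $\theta:D\to D'$ be the natural map, and let $\theta_0:D\to F\subset D'$ be its reduction. The kernel $\p$ of $\theta_0$ on $R$ lies in $\Lambda_c\setminus\{\m\}$, so it is $(c-1)$-good.

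Both $\theta$ and $\theta_0$ are $B$-algebra maps, so together they define a map $D\otimes_BD\to D'$. Since $D$ is finite over $B$, the ring $D\otimes_BD$ is a quotient of the power series ring over $B$ in two copies of $x_1,\ldots,x_{c-1}$. Taylor's formula holds in that ring. It shows that $R\to D'$ is the composite of $\tau_{c-1,\p}$ with the substitution $y_i\mapsto\theta(x_i)-\theta_0(x_i)$. These nilpotent elements generate $D'$ over $F$. Thus $D'$ is a quotient of some $F[y]/(y)^m$, compatibly with $\tau_{c-1,\p}$. We conclude by Lemma \ref{lem_kempf} ii).
\end{proof}

In the next statement $\rk$ denotes the rank over $S_c$.

\begin{prop}\label{prop_min}
Suppose that $\B$ satisfies $(H_c)$. On the set of submodules $E\subset M$ with $M/E$ finite over $S_c$, the function
$$\delta(E)=\s_c\rk(P/E^2)-\rk(M/E)$$
attains a maximum. Replace $\B$ by the subsystem defined by a maximizer. Then:
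\begin{itemize}
\item[i)] $\B$ still satisfies $(H_c)$;
\item[ii)] $\s_c\rk(P/E^2)\leq\rk(M/E)$ whenever $M/E$ is finite over $S_c$;
\item[iii)] if $c\leq n-2$, then $\B$ satisfies $(H_{c+1})$ after a linear change of the coordinates $x_{c+1},\ldots,x_n$.
\end{itemize}
\end{prop}

\begin{proof}
Let $F=\Frac(S_c)$. Let $\OO\subset F$ be the ring of the valuation given by the lexicographically smallest exponent. It dominates $S_c$ and has residue field $\K$. Given $E$, let $\tilde E$ and $\tilde Q$ be the kernels of
$$M\otimes_{S_c}\OO\to(M/E)\otimes_{S_c}F\qquad\text{and}\qquad P\otimes_{S_c}\OO\to(P/E^2)\otimes_{S_c}F.$$
We have $b(\tilde E,\tilde E)\subset\tilde Q$. The quotients by $\tilde E$ and $\tilde Q$ are finitely generated and torsion free over $\OO$. So they are free, of ranks $\rk(M/E)$ and $\rk(P/E^2)$. Reducing modulo the maximal ideal of $\OO$, we obtain a submodule $\overline E\subset M\otimes R_c$ with
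$$\codim\overline E=\rk(M/E),\qquad\codim\overline E^2\geq\rk(P/E^2).$$
Proposition \ref{prop_bound} gives $\delta(E)\leq C_c$. As $\s_c$ is rational, the maximum is attained.

The modification changes no localization at a point of $\Lambda_c\setminus\{\m\}$, which gives i). Assertion ii) follows from maximality and the additivity of the rank.

We now prove iii). We have $Z_c\cap\Lambda_c\subset\{\m\}$. This is trivial for $c=0$, and follows from i) and Lemma \ref{lem_Z} otherwise. Let $\p\in Z_c$. Then $V(\p)\subset Z_c$, so $R/\p$ is finite over $S_c$.

We claim that $\p\cap S_c\neq0$. Suppose not. The map $\tau_{c,\p}$ is $S_c$-linear, and induces surjections
$$(R/\p^m)\otimes_{S_c}\kappa(\p)\longrightarrow\kappa(\p)[y]/(y)^m.$$
By Lemma \ref{lem_kempf} ii), there is $m$ such that the base change of $\B$ to $(R/\p^m)\otimes_{S_c}F$ is not $\frac{\s_c}2$-semistable over $F$. Lemma \ref{lem_kempf} i) gives a submodule $V'$ of it with $\codim V'<\s_c\codim V'^2$. The preimage of $V'$ in $M$ contradicts ii). This proves the claim.

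By Lemma \ref{lem_Z}, $Z_c$ is therefore contained in a countable union of hypersurfaces $V(f_l)$ with $0\neq f_l\in S_c$. Since $\K$ is uncountable, after a linear change of $x_{c+1},\ldots,x_n$ no $f_l$ vanishes identically on the $x_{c+1}$-axis. Then
$$Z_c\cap\Lambda_{c+1}\subset Z_c\cap\Lambda_c\subset\{\m\}.$$
This change of coordinates affects neither $\Lambda_i$ nor $\tau_{i,\p}$ for $i\leq c$. So $(H_{c+1})$ holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm_quad}}

Start with $M=R^N$, with the bilinear map $b$ to $R^r$ attached to the given forms, and with the module $P$ generated by its values. Apply Proposition \ref{prop_min} for $c=0,1,\ldots,n-1$ in turn. At the first step $\delta(0)\leq\s_0r-N<0=\delta(M)$, so the maximizer is nonzero. The later steps do not change the rank over $R$.

We end with a subsystem, again denoted by $(M,P,b)$, in which $M$ is a nonzero submodule of $R^N$. It satisfies $(H_{n-1})$. With $t=x_n$, it also satisfies
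\begin{equation}\label{eq_stable}
\s_{n-1}\rk(P/E^2)\leq\rk(M/E)\qquad\text{whenever $M/E$ is finite over $\K[[t]]$}.
\end{equation}
We must find $u\in M\setminus\{0\}$ with $b(u,u)=0$. Fix $\s$ with $2<\s<\s_{n-1}$. For a submodule $E\subset M$, set
$$E^\sharp=\sum_{j\geq0}t^j(E:t^j)^2.$$
Using $E^\sharp$ in place of $E^2$ avoids the loss of a factor $2$ in the last variable.

\begin{lem}\label{lem_sharp}
There is a constant $C\geq0$ such that $\s\codim E^\sharp\leq\codim E+C$ for every submodule $E\subset M$ of finite codimension.
\end{lem}

\begin{proof}
Slices are taken along $t$. We first prove the following claim.

\textbf{Claim.} \emph{For each integer $a\geq0$ there is $l$ such that every submodule $E\subset M$ with $\codim E^{(0)}\leq a$ satisfies $\s_{n-1}\codim(E^2)^{(l)}\leq a$.}

The case $a=0$ is trivial. Let $M$ have $\mu$ generators. By Remark \ref{rem_CH}, such an $E$ contains $(g_1,\ldots,g_{n-1})M$ for Weierstrass polynomials $g_i$ of degree $a$. The quotient $M/(g_1,\ldots,g_{n-1})M$ is generated by $\mu a^{n-1}$ elements over $\K[[t]]$, and so is each of its submodules. Hence $E$ is generated by $q:=\mu(a^{n-1}+n)$ elements.

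Let $\Sigma_l\subset M^q$ be the set of tuples generating a submodule $E$ with
$$\codim E^{(0)}\leq a<\s_{n-1}\codim(E^2)^{(l)}.$$
These sets decrease with $l$. By Nakayama's Lemma, the first inequality can be tested modulo $\m^{a+1}$, and it implies $\m^aM\subset E+tM$. In that case $\m^{2a(l+1)}$ annihilates $P/(E^2+t^{l+1}P)$. So $\Sigma_l$ is defined by rank conditions modulo a power of $\m$.

If no $\Sigma_l$ is empty, Lemma \ref{lem_compact} gives an $E$ that satisfies both inequalities for all $l$. Then $M/E$ is finite over $\K[[t]]$ of rank at most $a$. The rank of $P/E^2$ equals $\codim(E^2)^{(l)}$ for $l$ large. This contradicts \eqref{eq_stable}, and the claim is proved.

Now let $C_{n-1}$ be given by Proposition \ref{prop_bound}. Choose $w$ such that $\s(\ell+C_{n-1})\leq\s_{n-1}\ell$ for all $\ell>w$. Choose $l$ such that the claim holds for all $a\leq w$. Given $E$, let $\ell_j=\codim E^{(j)}$, and let $j_0$ be the first index with $\ell_{j_0}\leq w$. By the definition of $E^\sharp$,
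$$(E^\sharp)^{(j)}\supset(E^{(j)})^2\qquad\text{and}\qquad(E^\sharp)^{(j+l)}\supset\big((E:t^j)^2\big)^{(l)}.$$
For $j<j_0$, the first inclusion gives $\s\codim(E^\sharp)^{(j)}\leq\ell_j$. For $j\geq j_0$, the second inclusion and the claim give $\s\codim(E^\sharp)^{(j+l)}\leq\ell_j$. Each of the $l$ remaining slices of $E^\sharp$ has codimension at most $(w+C_{n-1})/\s_{n-1}$, by the first inclusion. We conclude by summing and using \eqref{eq_slices}.
\end{proof}

The next lemma is the usual Gauss sum estimate, stated for dimensions.

\begin{lem}\label{lem_gauss}
Let $(V,W,b)$ be a system over $\K$. Let $d_\varrho$ be the dimension of the set of $\lambda\in W^*$ such that $\lambda\circ b$ has rank $\varrho$, with $d_\varrho=-\infty$ if this set is empty. If $U\subset V$ is a subspace of codimension $\ell$, then
$$\dim\{u\in U\mid b(u,u)=0\}\leq\dim V-\dim W+\max_\varrho\big(d_\varrho-\max(\varrho/2,\ell)\big).$$
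\end{lem}

\begin{proof}
For fixed $\dim V$ and $\dim W$ this is a first order statement about algebraically closed fields. So it suffices to prove it over $\overline{\mathbb F}_p$ for $p$ odd. Let the data be defined over $\mathbb F_q$, and let $\chi$ be a nontrivial additive character of $\mathbb F_q$. The number of $\mathbb F_q$-points of the set is
$$q^{-\dim W}\sum_{\lambda}\sum_{u\in U}\chi\big(\lambda(b(u,u))\big).$$
If $\lambda\circ b$ has rank $\varrho$, its restriction to $U$ has rank at least $\max(\varrho-2\ell,0)$. The inner sum then has modulus at most $q^{\dim V-\max(\varrho/2,\ell)}$. There are $O(q^{d_\varrho})$ such $\lambda$. The result follows from the Lang--Weil estimates \cite{LW}, letting $q$ grow.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_quad}]
Let $V=M/\m^mM$ and $W=P/\m^mP$. We claim that
\begin{equation}\label{eq_rank}
d_\varrho\leq(\varrho+C)/\s,
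\end{equation}
where $C$ is the constant of Lemma \ref{lem_sharp}, which does not depend on $m$.

Inside the set of $\lambda$ of rank $\varrho$, choose an irreducible locally closed subset $\Gamma$ of dimension $d_\varrho$ on which each of the forms $\lambda(t^jb)$ has constant rank. Let $\lambda\in\Gamma$, and let $E\subset M$ be the preimage of the radical of $\lambda\circ b$. It is an $R$-submodule of codimension $\varrho$, and the preimage of the radical of $\lambda(t^jb)$ is $(E:t^j)$.

A tangent vector to a variety of symmetric bilinear forms of constant rank vanishes on pairs of vectors of the radical. Hence every tangent vector to $\Gamma$ at $\lambda$, viewed as a linear form on $P$, vanishes on $t^j(E:t^j)^2$ for all $j$. So $d_\varrho\leq\codim E^\sharp$, and \eqref{eq_rank} follows from Lemma \ref{lem_sharp}.

The module $M$ is nonzero and torsion free. So there is $c$ such that $\ell:=\dim M/\m^cM$ exceeds $C/(\s-2)$. For $m\geq c$, apply Lemma \ref{lem_gauss} to $U=\m^cM/\m^mM$. By \eqref{eq_rank},
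$$d_\varrho-\max(\varrho/2,\ell)\leq\frac C\s-\Big(1-\frac2\s\Big)\ell<0.$$
Thus the zeros of $b(u,u)$ in $U$ form a set of dimension less than $\dim V-\dim W$. On the other hand, the zeros in $V$ are defined by $\dim W$ equations and include the origin. By Krull's theorem they form a set of dimension at least $\dim V-\dim W$.

Hence for every $m\geq c$ there is $u\in M\setminus\m^cM$ with $b(u,u)\in\m^mP$. By Lemma \ref{lem_compact}, there is $u\in M\setminus\m^cM$ with $b(u,u)=0$.
\end{proof}

\subsection{Proofs of Corollaries \ref{cor_hens} and \ref{cor_normal}}

\begin{proof}[Proof of Corollary \ref{cor_hens}]
We may assume that $L$ is finitely generated. Suppose first that $A$ is complete. Diagonal forms are covered by Theorem \ref{thm_diag}, and general forms by Theorem \ref{thm_brauer}.

For quadratic forms we use the classical arguments of \cite{La}. Suppose that, over some field $F$, any $r$ quadratic forms in more than $\rho r$ variables have a nontrivial common zero. Writing coordinates in a basis shows that the same holds over finite extensions of $F$. It holds over $F(T)$ with $2\rho$ in place of $\rho$, because looking for polynomials of degree at most $s$ leads to $2rs+O(1)$ equations in $N(s+1)$ unknowns. By Cohen's structure theorem, $L$ is finite over $\Kx(T_1,\ldots,T_m)$, where $\K$ is the residue field of $A$. So Theorem \ref{thm_quad} gives the bound $2^{n+m}r$.

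In general, $A$ has the Artin approximation property \cite{Po}. It follows that $\widehat A$ is a domain and that $F=\Frac(A)$ is existentially closed in $\widehat F=\Frac(\widehat A)$. In particular $L\otimes_F\widehat F$ is a domain, and the complete case gives a nontrivial zero with coordinates in it. Expand these coordinates in a basis of $L$ over $F$. Their finitely many nonzero coefficients satisfy a finite system of equations and inequations over $F$, which therefore has a solution in $F$. This gives a nontrivial zero in $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_normal}]
The extension has finitely many proper subfields containing $\Kx$, each of dimension at most $\delta/2$. So there is a subspace of dimension at least $\delta/2$ that meets each of them only in $0$. On this subspace, the coefficients $c_1,\ldots,c_s$ of the characteristic polynomial are forms of degrees $1,\ldots,s$. By Theorem \ref{thm_all} they have a nontrivial common zero, and this zero generates the extension. Multiplying it by a suitable element of $\K[[x]]$ clears the denominators of the other $c_i$.
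\end{proof}

\section{Some examples}

\begin{ex}\label{ex_sharp}
The form
$$\sum_{\alpha\in\{0,\ldots,d-1\}^n}x^\alpha X_\alpha^d$$
has no nontrivial zero over $\Kx$. Indeed, for any monomial order, its nonzero terms have initial exponents in distinct classes modulo $d\Z^n$. Taking $r$ copies in disjoint sets of variables gives $r$ forms in $d^nr$ variables with no nontrivial common zero. So Theorem \ref{thm_quad} is optimal, and the exponent $3n$ given by Theorem \ref{thm_diag} for $\Kx$ cannot be lowered below $n$.
\end{ex}

\begin{ex}
Let $n=2$, and let $\K$ have characteristic zero. The form $X^2-(x_1^2+x_2^2)Y^2$ has the zeros $(\xi_1,1)$ and $(\xi_2,1)$, where
$$\xi_1=x_1\left(1+x_2^2/x_1^2\right)^{1/2},\qquad\xi_2=x_2\left(1+x_1^2/x_2^2\right)^{1/2}.$$
The minimal cone of $\xi_1$, in the sense of \cite{ADR}, is generated by $(1,0)$ and $(-1,1)$. That of $\xi_2$ is generated by $(0,1)$ and $(1,-1)$. Every monomial order makes one of these two cones positive, so the form has a zero in Laurent series for every order. But it has no nontrivial zero in $\Kx$, since $x_1^2+x_2^2$ is not a square there. Solving an equation separately for each order is therefore not enough to solve it in power series.
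\end{ex}

\begin{rem}\label{rem_limit}
The proof of Theorem \ref{thm_quad} uses the fact that the singular locus of a quadratic form is a linear space. Because of this, a large family of degenerate forms produces a subsystem, and Proposition \ref{prop_min} removes it. In degree $d\geq3$ the singular locus is an arbitrary cone, and restricting to it does not give a system of the same kind. We do not know how to overcome this. Brauer's reduction avoids the difficulty, but the bound $\Omega(n,d,r)$ that it yields is far larger than $d^nr$.
\end{rem}

\section{The positive characteristic case}

Theorem \ref{thm_diag} holds in every characteristic, provided the degree is invertible. It remains to deal with the other degrees in Theorem \ref{thm_all}.

\begin{proof}[Proof of Theorem \ref{thm_all} in characteristic $p>0$]
We use induction on $d$, for all $r$ at once. The case $d=1$ is linear algebra. By Theorem \ref{thm_brauer} and the induction hypothesis, it suffices to treat one diagonal form $\sum a_iX_i^d$, with a bound depending only on $n$ and $d$. If $p$ does not divide $d$, this is Theorem \ref{thm_diag}.

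Suppose that $d=pd'$. Since $\K$ is perfect, the monomials $x^\alpha$ with $\alpha\in\{0,\ldots,p-1\}^n$ form a basis of $\Kx$ over $\Kx^p$. Write $a_i=\sum_\alpha x^\alpha b_{i\alpha}^p$. Then
$$\sum_ia_iX_i^d=\sum_\alpha x^\alpha\Big(\sum_ib_{i\alpha}X_i^{d'}\Big)^p.$$
The forms $\sum_ib_{i\alpha}X_i^{d'}$ have degree $d'<d$, and there are $p^n\leq d^n$ of them. By induction they have a nontrivial common zero once the number of variables is at least $\Omega(n,d-1,d^n)$. This bound does not depend on $\K$ or on $p$.
\end{proof}

\begin{rem}
The proof of Theorem \ref{thm_quad} uses characteristic zero in an essential way in Lemma \ref{lem_kempf}, which descends a filtration to the field $\Frac(S_c)$. In positive characteristic this field is imperfect, and we do not claim the bound $2^nr$ there.
\end{rem}

\end{document}
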